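\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[shortlabels]{enumitem}
\usepackage[all]{xy}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question*}{Question}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\hX}{\widehat X}

\title{On the index of birationally rigid Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
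\keywords{Fano threefold, Fano index, birational rigidity, Sarkisov link}
\subjclass[2020]{14J45, 14E05, 14E30, 14J30}

\begin{document}

\begin{abstract}
Let $X$ be a complex Fano threefold of Picard rank 1 with $\QQ$-factorial terminal singularities. We prove that if $X$ is birationally rigid, then its Fano index equals 1. This answers a question of Duarte Guerreiro and Okada. We also show that the analogous statement fails in high dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{The Fano index}

This note is concerned with a numerical obstruction to birational rigidity. We work over $\CC$. By a \emph{$\QQ$-Fano variety} we mean a projective variety $X$ of Picard rank~1 with $\QQ$-factorial terminal singularities and ample anticanonical divisor. In other words, $X$ is a Mori fibre space over a point.

\begin{definition}
A $\QQ$-Fano variety $X$ is \emph{birationally rigid} if the total space of every Mori fibre space birational to $X$ is isomorphic to $X$. If, in addition, all birational self-maps of $X$ are biregular, then $X$ is \emph{birationally superrigid}. The \emph{Fano index} of $X$ is the largest integer $q$ such that $-K_X\sim_\QQ qA$ for some Weil divisor $A$.
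\end{definition}

Quasi-smooth terminal Fano threefold hypersurfaces of index 1 are birationally rigid by the work of A.~Corti, A.~Pukhlikov and M.~Reid \cite{CPR} and of I.~Cheltsov and J.~Park \cite{CP}. Many further rigid threefolds of index 1 are known; see \cite{DO} for a survey. In \cite[Question~69]{DO} one finds the following problem.

\begin{question*}[Duarte Guerreiro--Okada]
Does there exist a birationally rigid $\QQ$-Fano threefold of Fano index at least 2?
\end{question*}

The answer is known to be negative in several classes. H.~Abban, I.~Cheltsov and J.~Park \cite{ACP} treated the 35 families of quasi-smooth hypersurfaces of higher index, and T.~Duarte Guerreiro \cite{Dua} treated quasi-smooth complete intersections of codimension~2. For some families of codimension 4, see \cite{CD}. Yu.~Prokhorov \cite{Pro22} proved that $\QQ$-Fano threefolds of index at least 8 are rational. These works rely either on explicit equations or on computer lists of numerical types. Our goal is to answer the question in general.

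\begin{theorem*}
Let $X$ be a birationally rigid $\QQ$-Fano threefold. Then the Fano index of $X$ equals $1$; \textit{i.e.}~the class of $-K_X$ generates $\Cl(X)$ modulo torsion.
\end{theorem*}

The singularities of $X$ need not be cyclic quotients, and $\Cl(X)$ may have torsion. The proof uses neither equations nor a computer.

To disprove rigidity, it is not enough to find a Sarkisov link, since the link might lead back to $X$. We turn this possibility into a constraint: a self-link permutes the prime divisors of $X$, and such a permutation cannot only lower small degrees (Section~\ref{sec: links}). It follows that at most one prime divisor of small degree has degree not divisible by the Fano index (Section~\ref{sec: RR}). This contradicts the Riemann--Roch formula for all but one series of baskets (Section~\ref{sec: baskets}), and that series is excluded in Section~\ref{sec: three}.

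\begin{remark}
Rigidity cannot be replaced by \emph{solidity}, which only forbids birational maps to Mori fibre spaces with positive-dimensional base. Indeed, T.~Okada \cite{Oka} found solid threefolds of index 2 and 3. Nor does the theorem extend to arbitrary dimension; see Section~\ref{sec: high}.
\end{remark}

\begin{notation}
For a $\QQ$-Fano variety $X$, we denote by $q$ its Fano index, by $A$ an ample generator of $\Cl(X)$ modulo torsion, and by $\tau$ the torsion subgroup of $\Cl(X)$. The \emph{degree} of a Weil divisor $D$ is defined by $D\sim_\QQ(\deg D)A$. The discrepancy of an exceptional divisor $F$ is $a(F)$. Finally, $x_+=\max(x,0)$, and $\|x\|$ is the distance from $x$ to $\ZZ$.
\end{notation}

\section{Sarkisov links on rigid threefolds}\label{sec: links}

In Sections~\ref{sec: links}--\ref{sec: three}, $X$ is a birationally rigid $\QQ$-Fano threefold.

\subsection{Self-links}

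Let $F$ be an exceptional prime divisor over $X$. The \emph{excess} of an effective divisor $D$ at $F$ is the number
\[
\eps_F(D)=\ord_F(D)-\frac{\deg D}{q}\,a(F).
\]
It is additive in $D$. The excess of a linear system is the smallest excess of its members. It can be computed on any set of members spanning the system.

A mobile system $\mathcal N$ has positive excess at some $F$ if and only if $-(K_X+c\mathcal N)$ is ample, where $c$ is the canonical threshold of $(X,\mathcal N)$. In this situation, V.~Alexeev's construction (see \cite{Ale} and \cite[Section~4]{Pro10}) gives a Sarkisov link
\begin{equation}\label{eq: link}
\vcenter{\xymatrix{
Y\ar@{-->}[r]\ar[d]_f & \overline Y\ar[d]^{g}\\
X\ar@{-->}[r]^{\chi} & X'.
}}
\end{equation}
Here $f$ is an extremal divisorial contraction whose exceptional divisor $E$ is crepant for $(X,c\mathcal N)$, so that $\eps_E(\mathcal N)>0$. The top arrow is a sequence of log flips between $\QQ$-factorial terminal threefolds of Picard rank 2, and $g$ is a $K$-negative extremal contraction. As $X$ is rigid, $g$ contracts a divisor $E'\ne E$, and we may identify $X'$ with $X$. We also regard $E'$ as a divisor on the source of $\chi$, and $E$ as a divisor on its target.

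\begin{lemma}[\textit{cf.} {\cite[Section~4]{Pro10}}]\label{lem: degree}
The divisors $E$ and $E'$ have the same degree $e$, and every effective divisor $D$ on $X$ satisfies
\begin{equation}\label{eq: degree}
\deg\chi_*D=\deg D-e\,\eps_E(D).
\end{equation}
\end{lemma}
\begin{proof}
Both $\Cl(X)/\langle E'\rangle$ and $\Cl(X')/\langle E\rangle$ are isomorphic to $\Cl(Y)/\langle E,E'\rangle$. Their orders are $|\tau|\deg E'$ and $|\tau|\deg E$, which gives the first claim. The strict transform of $D$ on $Y$ is $\QQ$-linearly equivalent to $-\frac{\deg D}{q}K_Y-\eps_E(D)E$. Pushing it forward to $X'$ gives \eqref{eq: degree}.
\end{proof}

\subsection{Divisors of positive excess}

The following proposition is our main tool.

\begin{proposition}\label{prop: key}
Let $F$ be an exceptional prime divisor over $X$ and $m$ be a positive integer. Assume that $\eps_F(D)\geqslant0$ for every effective divisor $D$ of degree less than $m$. Then at most one prime divisor of degree at most $m$ has positive excess at $F$.
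\end{proposition}
\begin{proof}
Suppose there are two, $T_1$ and $T_2$. Let $\mathcal S$ consist of $T_1$, $T_2$ and all prime divisors of degree less than $m$. For a sufficiently divisible $k$, the divisors $\frac{k}{\deg D}D$ with $D\in\mathcal S$ are linearly equivalent. They span a mobile system $\mathcal M$, which contains the pencil $\mathcal P$ spanned by the multiples of $T_1$ and $T_2$. The system $\mathcal N=k\mathcal M+\mathcal P$ has positive excess at $F$. Hence there is a link \eqref{eq: link} with
\[
k\,\eps_E(\mathcal M)+\eps_E(\mathcal P)>0.
\]
By \eqref{eq: degree}, the numbers $e\,\eps_E(\mathcal M)\leqslant e\,\eps_E(\mathcal P)$ are integers not exceeding $k$. Therefore, $\eps_E(\mathcal M)\geqslant0$ and $\eps_E(\mathcal P)>0$. So, all members of $\mathcal S$ have non-negative excess at $E$, and $T_1$, $T_2$ have positive excess.

Set $\Phi(E')=E$, and $\Phi(D)=\chi_*D$ for all other prime divisors $D$. This extends additively to a permutation $\Phi$ of the effective divisors on $X$. We may assume that $T_1\neq E'$. Let $V$ be the set of effective divisors of degree less than $\deg T_1$; it is a finite disjoint union of projective spaces. Lemma~\ref{lem: degree} shows that $\Phi(V)\subseteq V$ and $\Phi(T_1)\in V$.

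We claim that $\Phi(V)=V$, as in Ax's theorem \cite{Ax}. Stratify $V$ by the values of $\ord_E$ and $\ord_{E'}$. There are finitely many strata, and on each of them $\Phi$ is induced by a linear injection between spaces of sections. Hence the constructible sets $V$ and $\Phi(V)$ have the same Hodge--Deligne polynomial. This polynomial is additive and does not vanish on a non-empty constructible set, so the claim follows. Thus $\Phi(T_1)\in\Phi(V)$, although $T_1\notin V$. This contradicts the injectivity of $\Phi$.
\end{proof}

\section{Divisors of small degree}\label{sec: RR}

\subsection{Terminal points}

Let $P$ be a terminal threefold point of index $r$. We use the following facts.
\begin{enumerate}[label=(T\arabic*)]
\item Every $\QQ$-Cartier Weil divisor is linearly equivalent to a multiple of $K$ near $P$; see \cite[Corollary~5.2]{Kaw88}. We denote by $C_P\simeq\ZZ/r$ the group of such local classes. The local fundamental group is also cyclic of order $r$, since the index-one cover is an isolated hypersurface singularity; see \cite{Reid}.
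\item If $r>1$, there is a divisor $F$ over $P$ with $a(F)=1/r$; see \cite{Kaw92}. For an effective $\QQ$-Cartier Weil divisor $D$, the integer $t=r\ord_F(D)$ then satisfies $D\sim-tK$ near $P$.
\item If $r\geqslant5$, then $P$ is analytically isomorphic to
\[
\{xy=\varphi(z^r,w)\}\big/\tfrac1r(b,-b,1,0).
\]
Its basket consists of $\ord_w\varphi(0,w)$ points of index $r$; see \cite{Mori,Reid}.
\end{enumerate}

\subsection{Riemann--Roch formula}

Let $W$ be a terminal projective threefold with $-K_W$ nef and big, and $D$ be a $\QQ$-Cartier Weil divisor. If $Q=\frac1r(1,-1,b)$ is a point of the basket of $W$ and $D\sim iK_W$ at $Q$, we set
\[
c_Q(D)=r\left\|\frac{ib}{r}\right\|,\qquad
\Sigma(D)=\sum_Q\frac{c_Q(D)\,(r-c_Q(D))}{2r}.
\]
Apply Reid's formula \cite[Theorem~10.2]{Reid} to $D$ and $D+K_W$, and use the equality $-K_Wc_2+\sum(r-1/r)=24$. This gives (\textit{cf.} \cite{ABR})
\begin{equation}\label{eq: RR}
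\chi(\mathcal O(D))-\chi(\mathcal O(D+K_W))=2-\tfrac12K_WD^2-\Sigma(D).
\end{equation}
Moreover, $-K_Wc_2\geqslant0$ by \cite{KMMT}, so $\sum(r-1/r)\leqslant24$.

Assume that $-K_W\sim qL$ for a Weil divisor $L$. By (T1), every index $r$ is prime to $q$, and $c=c_Q(L)$ is prime to $r$. We record the basket as the multiset $B$ of pairs $(c,r)$. Set
\[
\sigma=\sum_Bc,\qquad d=qL^3,\qquad h_k=h^0(W,kL),\qquad s_k=h_k-h_{k-q}.
\]
Thus $s_0=1$, and $s_k=0$ for $k<0$. For $k\geqslant1$, the Kawamata--Viehweg vanishing theorem shows that $s_k$ is given by \eqref{eq: RR} with $D=kL$. Since $\|x\|(1-\|x\|)=x-x^2+2\sum_{j\geqslant1}(x-j)_+$ for $x\geqslant0$, we obtain
\begin{equation}\label{eq: sk}
\begin{aligned}
d&=2s_1-4+\sigma-\sum_B\frac{c^2}{r},\\
s_k&=2+k^2(s_1-2)+\binom k2\sigma-\sum_B\sum_{j\geqslant1}(kc-jr)_+\qquad(k\geqslant1).
\end{aligned}
\end{equation}
As the singularities are isolated, the denominator of $L^3$ divides the least common multiple of the indices. Hence $q$ divides the numerator of $d$.

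\subsection{The torsion cover}

From now on, we assume that $q\geqslant2$ and look for a contradiction. Let $\pi\colon\hX\to X$ be the Galois cover defined by $\tau$, with group $G=\operatorname{Hom}(\tau,\CC^*)$. It is \'etale over the smooth locus, so $\hX$ is a terminal Fano threefold. For $L=\pi^*A$, we have $-K_{\hX}\sim qL$ and
\[
H^0(\hX,kL)=\bigoplus_{D\in\Cl(X),\ \deg D=k}H^0(X,D).
\]
The fibre over $P\in X$ has $|\ker(\tau\to C_P)|$ points, each of index $|\operatorname{coker}(\tau\to C_P)|$. The symbols $B$, $\sigma$, $d$, $h_k$ and $s_k$ will refer to $(\hX,L)$. Let $R$ be the largest index of a point of $\hX$.

\begin{lemma}\label{lem: small}
At most one prime divisor $T\subset X$ has degree less than $\max(R,q)$ and not divisible by $q$. Let $\delta$ be its degree, or $\delta=\infty$ if there is no such divisor. Then the following hold:
\begin{enumerate}[label=\rm(\arabic*)]
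\item One has $s_k=s_{k-\delta}$ whenever $k<\max(R,q)$ and $q\nmid k$.
\item Assume that $R>1$. Let $P\in X$ be the image of a point of index $R$, and $n=|\pi^{-1}(P)|$. If $\delta<R$, then every effective divisor of degree $R$ through $P$ contains $T$, and $s_R-s_{R-\delta}=h_R-h_{R-\delta}\leqslant n$. If $\delta\geqslant R$, then $s_R\leqslant n+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose there are two prime divisors of degree less than $q$. Choose $T_1$ and $T_2$ with the smallest possible degrees $k_1\leqslant k_2$. Let $F$ be obtained by blowing up the generic point of a curve in $T_1\cap T_2$. Then $\eps_F(T_i)\geqslant1-k_i/q>0$, and every effective divisor of degree less than $k_2$ is a multiple of $T_1$. This contradicts Proposition~\ref{prop: key}.

Now let $R>1$, let $r$ be the index of $P$, and take $F$ over $P$ as in (T2). Let $D$ be effective of degree $k\leqslant R$, and $t=r\ord_F(D)$. Pulling the local relation $D\sim-tK_X$ back to $\hX$, we get $qt\equiv k\pmod R$. On the other hand,
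\[
\eps_F(D)=\frac{qt-k}{qr}.
\]
If $k<R$, or if $k=R$ and $P\in D$, then $qt-k>-R$. In these cases $\eps_F(D)\geqslant0$, with strict inequality when $q\nmid k$. Note that $q\nmid R$. By Proposition~\ref{prop: key} with $m=R$, there is at most one prime divisor which either has degree less than $R$ and not divisible by $q$, or has degree $R$ and passes through $P$. In particular, $T$ is unique.

For $k$ as in (1), every effective divisor of degree $k$ contains $T$. Hence $h_k=h_{k-\delta}$, and (1) follows. The sections of $RL$ vanishing on $\pi^{-1}(P)$ form a $G$-invariant subspace of codimension at most $n$. It is spanned by equations of divisors on $X$ through $P$. If $\delta<R$, all these divisors contain $T$. If $\delta\geqslant R$, they are all prime, so there is at most one. This proves (2).
\end{proof}

\begin{example}
A quasi-smooth hypersurface $X_{38}\subset\PP(2,3,5,11,19)$ has $q=2$, a point of index 11, and prime divisors of degrees 3 and 5. So, it is not rigid, in accordance with \cite{ACP}.
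\end{example}

\section{Baskets}\label{sec: baskets}

Fix a prime divisor $p$ of $q$. We call $k$ a \emph{test degree} if $0<k<\max(R,p)$ and $p\nmid k$. In this section we use only formulas \eqref{eq: sk} and the following conditions, which were established above:
\begin{enumerate}[label=(\alph*)]
\item\label{a} All indices in $B$ are prime to $p$, and $\sum_B(r-1/r)\leqslant24$. The number $d$ is positive, and its numerator is divisible by $p$.
\item\label{b} One has $s_k=s_{k-\delta}$ for every test degree $k$.
\item\label{c} If $\delta<R$ and a pair $(c,R)$ occurs exactly $n\geqslant1$ times in $B$, then $s_R-s_{R-\delta}\leqslant n$.
\end{enumerate}

\begin{proposition}\label{prop: baskets}
One has $p=2$, and $B$ consists of copies of $(1,3)$.
\end{proposition}

The proof occupies the rest of the section. By \ref{b}, if $s_k\ne0$ for some test degree, then the first such degree is $\delta$, and $s_\delta=1$. In particular, $s_1\in\{0,1\}$. When we discard a basket by just giving $d$, this value violates \ref{a}.

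Following J.\,A.~Chen and M.~Chen \cite{CC}, we write each pair $(c,r)$ as a sum of $c$ \emph{pieces} $(1,j)$ with $j\in\{\lfloor r/c\rfloor,\lceil r/c\rceil\}$. Thus $B$ is obtained from its $\sigma$ pieces by gluing pieces with consecutive values of $j$. A piece with $p\mid j$ must be glued. Let $n_j$ be the number of pieces $(1,j)$, and $\nu_j=\sum_{i\geqslant j}n_i$. Let $\gamma$ be the sum of $\min(\alpha,\beta)$ over the pairs of $B$ of the form $\alpha(1,2)+\beta(1,3)$.

For $k\leqslant6$, the function $\sum_j(kc-jr)_+$ is linear on each cone spanned by $(1,i)$ and $(1,i+1)$, except that it breaks along $(2,5)$ for $k=5$. Hence
\[
s_2=4s_1-6+\sigma,\quad s_3=9s_1-16+3\sigma-n_2,\quad s_4=16s_1-30+6\sigma-2n_2-n_3.
\]
If $p$ is odd, then 2 is a test degree, so $(s_1,s_2,\sigma)$ is $(1,1,3)$, $(0,0,6)$ or $(0,1,7)$. If $s_1=0$, we get
\begin{equation}\label{eq: nu}
\begin{aligned}
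n_2&=3s_2+2-s_3, & n_3&=4-2s_2+s_3-\nu_4,\\
s_4&=2s_2+s_3-2+\nu_4,\quad & s_5&=2s_2+2s_3-4+\nu_4+\nu_5+\gamma,\\
&& s_6&=3s_2+3s_3-4+\nu_4+\nu_5+\nu_6.
\end{aligned}
\end{equation}
We often bound $d$ using $\sum c^2/r\geqslant(\sum c)^2/\sum r$. For the three triples above, it gives $\sum_Br\geqslant10$, $19$ and $17$, respectively.

\subsection{Case $\boldsymbol{\max(R,p)\leqslant6}$}

If $m_{c,r}$ is the multiplicity of $(c,r)$ in $B$, then
\begin{equation}\label{eq: 6d}
6d=s_4-s_2-\tfrac12m_{1,4}-\tfrac15m_{1,5}+\tfrac15m_{2,5}.
\end{equation}
Let $p=5$. Then $s_2,s_4\in\{0,1\}$ and $d\leqslant1/6$, whereas $12d\in5\ZZ$.

Let $p=3$ and $R\leqslant4$. Then $4d=8s_1-16+3\sigma-n_2$ is a positive multiple of~3. This forces $B=\{2\times(1,2),5\times(1,4)\}$ and $\delta=2$. But $s_4-s_2=7$, contradicting \ref{c}.

Let $p=3$ and $R=5$. Then $20d\in3\ZZ$, so $6d\geqslant9/10$. Also $n_3=m_{2,5}\leqslant\min(n_2,3)$. By \eqref{eq: 6d}, we have $s_4>s_2$; hence $\delta\in\{1,4\}$. If $\delta=1$, then $s_3=s_4\geqslant2$, so $n_2=n_3=0$ and $(s_3,s_4)=(2,4)$, which is absurd. If $\delta=4$, then $\sigma=6$ and $(n_2,n_3)=(2,1)$, so $6d\leqslant3/5$.

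Let $p=2$. If $R\leqslant3$, we are done, so assume that $R=5$. Then $0\leqslant n_2\leqslant\sigma/2$. If $s_1=1$, then $s_3=s_2$ gives $\sigma=3$ and $n_2=1$, whence $d\leqslant0$. If $s_1=0$, then $s_3\in\{0,1\}$ gives $\sigma=6$ and $n_2\in\{1,2\}$. For $n_2=2$, we get $d\leqslant0$. For $n_2=1$, we have $\delta=3$ and $d=2(m_{1,5}-1)/15$. Thus $s_5-s_2=2m_{1,5}-1\geqslant3$, contradicting \ref{c} for the pair $(2,5)$.

From now on, $\max(R,p)\geqslant7$. So, every positive $k\leqslant6$ prime to $p$ is a test degree.

\subsection{Case $\boldsymbol{s_1=1}$}

Here $\delta=1$. If $p=2$, then $s_3=s_2$ gives $n_2=2\sigma-5$. Since $n_2<\sigma$, either $\sigma=3$ or $B=\{(4,9)\}$. In the latter case $(s_4,s_5)=(3,4)$, contradicting \ref{b}. Thus $\sigma=3$ for all $p$.

We have $n_2+n_3=2$. For odd $p$, this is the equality $s_4=s_3$. For $p=2$, it follows from $n_2=1$, $n_3\geqslant1$ and $\sum r\geqslant10$. If $n_2=2$, then $d<0$. If $n_2=0$, then $s_3\ne s_2$, so $p=3$, $B=\{(3,10)\}$ and $d=1/10$. If $n_2=1$, there are two possibilities:
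\begin{itemize}
\item $B=\{(2,5),(1,r)\}$ with $r\geqslant6$, and $(s_4,s_5)=(1,2)$;
\item $B=\{(1,2),(1,3),(1,r)\}$ with $r\geqslant7$, and $(s_5,s_6)=(1,2)$.
\end{itemize}
Both contradict \ref{b}.

\subsection{Reduction to three cases}

Now $s_1=0$. We claim that $(s_2,s_3)$ is $(1,0)$, $(0,1)$ or $(0,0)$. For $p\geqslant5$, this is immediate from \ref{b}.

Let $p=2$. Then $s_3\in\{0,1\}$, so $s_2\geqslant0$ and $n_2\geqslant1$ by \eqref{eq: nu}. The pieces $(1,2)$ must be glued, so $n_3,\gamma\geqslant1$. If $s_3=0$, this yields $s_2\leqslant1$. If $s_3=1$, then $s_5=s_2$, \textit{i.e.}~$s_2+\nu_4+\nu_5+\gamma=2$. For $s_2>0$ we get $B=\{(5,11),2\times(1,3)\}$. But then $(s_4,s_7)=(1,2)$, contradicting \ref{b}.

Let $p=3$ and $s_2=1$. Then $s_4=1$ and $s_5=s_3$. So, $\nu_4=1-s_3$ and $n_3=1+2s_3$, whence $s_3\in\{0,1\}$. If $s_3=1$, then $\gamma=1$, $B=\{3\times(1,2),(4,11)\}$ and $d=1/22$.

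Let $p=3$ and $s_2=0$. Then $s_4\in\{0,1\}$, $n_2=2-s_3$ and $n_3=2s_3+2-s_4$, whence $-1\leqslant s_3\leqslant2$. If $s_3=2$, then $\nu_4\leqslant1$, $B=\{(6,19)\}$ and $d=2/19$. If $s_3=-1$, then $n_3=0$ and $B$ contains $3\times(1,2)$. The other pairs satisfy $\sum c=3$ and $\sum c^2/r<1/2$, so \ref{a} gives $\sum r=19$ for them. They are therefore $\{(3,19)\}$, $\{(2,11),(1,8)\}$ or $\{(1,5),2\times(1,7)\}$, and $d=1/38$, $1/88$ or $1/70$. The claim is proved.

\subsection{Case $\boldsymbol{(s_2,s_3)=(1,0)}$}

Here $n_2=5$, $n_3=2-\nu_4$ and $s_4=\nu_4$. We have $\nu_4=1$: for odd $p$ because $\delta=2$, and for $p=2$ because $n_3\geqslant1$ and $\sum r\geqslant17$. The basket $\{5\times(1,2),(2,7)\}$ has $d<0$. So, for some $0\leqslant\alpha\leqslant5$,
\[
B=\{(1+\alpha,3+2\alpha),\,(5-\alpha)\times(1,2),\,(1,r)\},\qquad d=\frac14-\frac1{4(3+2\alpha)}-\frac1r.
\]
Thus $r\geqslant5$, $s_5=\min(\alpha,1)$ and $s_6=1+\nu_6$.

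If $p=2$, then $\alpha=5$ and $\delta=5$. From $s_7=3-(7-r)_+=s_2$ we get $r=5$. But then $s_9=2\ne s_4$. Let $p$ be odd. If $\alpha=0$, then $p\geqslant5$ and $r\geqslant7$. If $\alpha>0$, then $s_5\ne s_3$, so $p=5$ and $r\geqslant6$. In both cases $s_6=2\neq s_4$, contradicting \ref{b}.

\subsection{Case $\boldsymbol{(s_2,s_3)=(0,1)}$}

Here $n_2=1$, and $\sum r\geqslant19$ gives $\nu_4+\nu_5\geqslant2$. If $p=2$, then $\delta=3$ and $s_5\geqslant\gamma>0=s_2$, which is impossible. If $p\geqslant5$, then $\delta=3$, $s_4=0$ and $s_6=1$. This means that
\begin{equation}\label{eq: 01}
\nu_4=\nu_5=1,\qquad\nu_6=0.
\end{equation}
If $p=3$, then $s_4+s_5\leqslant1$, which leaves two possibilities. The first is $\nu_4=2$ and $\nu_5=\gamma=0$. Then $B$ is the union of $\{(1,2)\}$ with $\{(5,17)\}$, $\{(4,13),(1,4)\}$ or $\{(3,10),(2,7)\}$, and $d=1/34$, $1/52$ or $1/35$. The second is $\nu_4=\nu_5=1$. Then $B=\{(5,14),(1,r)\}$ and $\delta=5$, so $s_7=2-(7-r)_+$ vanishes, and \eqref{eq: 01} holds again.

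Under \eqref{eq: 01}, we have $B=\{(1+\beta,2+3\beta),(4-\beta)\times(1,3),(1,5)\}$ with $0\leqslant\beta\leqslant4$. The positive values of $d$ are $1/120$, $2/165$ and $1/70$. As $p$ is odd, they violate \ref{a}.

\subsection{Case $\boldsymbol{(s_2,s_3)=(0,0)}$}

Here $n_2=2$, $n_3=4-\nu_4$ and $s_4=\nu_4-2$. If $\nu_4=4$, then $p$ is odd and $s_4=2$, which is impossible. If $\nu_4\leqslant1$, then $\sum r\geqslant19$ shows that $B$ contains a pair $(1,r)$ with $r\geqslant6$, and $d\leqslant1/13-1/r$. So, $r\geqslant14$. The other pairs contribute at least 11 to $\sum(r-1/r)$, contradicting \ref{a}.

\subsubsection{} Let $\nu_4=3$. If $p=2$, then $(3,7)\in B$ and $\nu_5=s_5\leqslant1$. Hence $B=\{(3,7),(3,13)\}$ and $s_5=s_7=1$, contradicting \ref{b}. So, $p$ is odd and $\delta=4$.

If $p=3$, then $s_5=0$, \textit{i.e.}~$\nu_5+\gamma=1$. For $\nu_5=0$, we get $d\leqslant2-9/7-3/4<0$. For $\gamma=0$, the positivity of $d$ shows that $B$ is the union of $\{2\times(1,2),(1,r)\}$ with $\{(3,11)\}$ or $\{(2,7),(1,4)\}$, where $r\geqslant7$. Then $s_7=2$, so 7 is not a test degree. Hence $R=7$ and $d=1/28$.

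If $p\geqslant5$, then $s_6=0$, so the pieces have $j=2,2,3,4,4,5$. For $\gamma=0$, we get $d\leqslant0$. Hence $s_5=1$ and $p=5$. Then $B$ is $\{(3,7),(3,13)\}$ or $\{(3,7),(1,4),(2,9)\}$, and $s_7=1\ne s_3$.

\subsubsection{} Let $\nu_4=2$ and $n_4\geqslant1$. If $n_4=2$ or $(2,9)\in B$, then $d\leqslant0$. Hence $B=B_0\cup\{(1,r)\}$, where $B_0$ is glued from pieces with $j=2,2,3,3,4$. The table lists all possibilities.
\[
\begin{array}{clcc}
\toprule
 & B_0 & d+1/r & (s_5,s_6,s_7,s_8)\text{ for }r\geqslant9\\
\midrule
1 & 2\times(1,2),\ 2\times(1,3),\ (1,4) & 1/12 & \\
2 & 2\times(1,2),\ (1,3),\ (2,7) & 2/21 & \\
3 & 2\times(1,2),\ (3,10) & 1/10 & \\
4 & (1,2),\ (2,5),\ (1,3),\ (1,4) & 7/60 & (0,0,0,1)\\
5 & (1,2),\ (2,5),\ (2,7) & 9/70 & (0,0,1,1)\\
6 & (3,7),\ (1,3),\ (1,4) & 11/84 & (0,0,1,1)\\
7 & (3,7),\ (2,7) & 1/7 & (0,0,2,1)\\
8 & (1,2),\ (3,8),\ (1,4) & 1/8 & (0,0,0,2)\\
9 & 2\times(2,5),\ (1,4) & 3/20 & (1,0,1,2)\\
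\bottomrule
\end{array}
\]
In rows 1--3, the two inequalities in \ref{a} leave only $r=11$, with $d=1/231$ or $1/110$. In rows 4--9 with $r\leqslant8$, the positive values of $d$ are $1/280$, $1/168$, $1/56$, $1/140$ and $1/40$. For $r\geqslant9$, the last column contradicts \ref{b} in rows 5--9. In row~4, either $r=9$ and $d=1/180$, or $r\geqslant10$ and $s_8=s_9=1$, which again contradicts \ref{b}.

\subsubsection{} Let $\nu_4=\nu_5=2$. Then $B=B_0\cup B_1$, where $B_0$ is glued from $2\times(1,2)$ and $2\times(1,3)$, while $B_1$ has pieces $(1,u)$ and $(1,v)$ with $5\leqslant u\leqslant v$. Since $d>0$, we have $v\geqslant6$. Moreover, $s_5=\gamma$ and $s_6=\nu_6\geqslant1$. The case $B_0=\{2\times(2,5)\}$ is excluded by $s_5=2$.

If $p=2$, then $B_0=\{(3,7),(1,3)\}$ and $\delta=5$. As $s_7=4-(7-u)_+-(7-v)_+>0$, the degree 7 is not a test degree. So, $R=v=7$ and $s_7\geqslant2$, contradicting \ref{c} for the pair $(3,7)$.

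If $p=3$, then $B_0=\{(1,2),(3,8)\}$ and $\delta=5$. Now $s_7=3-(7-u)_+-(7-v)_+$ vanishes, so $B_1=\{(2,11)\}$ and $d=1/88$.

If $p\geqslant5$, then $\delta=6$ and $u=5$. For $\gamma>0$, we must have $p=5$ and $B_1=\{(2,11)\}$. Then $B_0$ is one of the two baskets just considered, and $d=4/231$ or $1/88$. For $\gamma=0$, the positivity of $d$ gives $B_1=\{(1,5),(1,v)\}$ and $d=2/15-1/v$. Either $v=8$ and $d=1/120$, or $v\geqslant9$ and $s_8=1\ne s_2$.

Proposition~\ref{prop: baskets} is proved.

\section{Baskets of points of index 3}\label{sec: three}

By Proposition~\ref{prop: baskets}, the number $q$ is even and $B=\{N\times(1,3)\}$. Thus
\[
d=2s_1-4+\tfrac23N,\qquad s_2=4s_1-6+N,\qquad s_3=9s_1-16+3N.
\]

\begin{lemma}\label{lem: N}
One has $q=2$, and $\hX$ has $N$ points of index $3$, which form a single $G$-orbit. Moreover, either $s_1=1$ and $N\in\{4,5\}$, or $s_1=0$ and $N\in\{7,8\}$.
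\end{lemma}
\begin{proof}
Since $d>0$, we have $N\geqslant4$ if $s_1=1$, and $N\geqslant7$ if $s_1=0$. In both cases $s_3\geqslant5$. If $q\geqslant4$, then Lemma~\ref{lem: small} gives $s_3\leqslant1$; hence $q=2$. Let $n\leqslant N$ be the size of an orbit of points of index 3. By Lemma~\ref{lem: small}(2), we have $n\geqslant2N-5$ if $s_1=1$, and $n\geqslant3N-17$ if $s_1=0$. This bounds $N$ as claimed and shows that $n>N/2$ for every such orbit. So, there is only one orbit, and each of its points contributes one pair to $B$.
\end{proof}

In particular, $N$ divides $|\tau|$. This already proves the main theorem when $\Cl(X)\simeq\ZZ$. We now treat the remaining cases.

\subsection{Case $\boldsymbol{s_1=0}$}

We apply \eqref{eq: RR} on $X$ itself. For $0\ne\theta\in\tau$, its left-hand side vanishes, so $\Sigma(\theta)=2$; \textit{cf.} \cite[Section~2]{Pro10}. Since $h_1=0$, the left-hand side also vanishes for every class of degree 1. Hence $\Sigma$ is constant on the classes of degree~1.

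Let $N=7$, and choose $\theta$ of order 7. Consider the points $Q$ of the basket of $X$ with $c_Q(\theta)\neq0$. Such a point contributes $\frac r7\cdot3$, $\frac r7\cdot5$ and $\frac r7\cdot6$, in some order, to $7\Sigma(\theta)$, $7\Sigma(2\theta)$ and $7\Sigma(3\theta)$. As these three numbers equal 14, we get $\sum r=21$. The only way to write 14 as a sum of three terms from $\{3,5,6\}$ is $3+5+6$. So, there are three such points $Q_1,Q_2,Q_3$, all of index 7, with $c_{Q_i}(\theta)=i$.

Their total contribution to $7\Sigma(D)$ is constant for $D\in A+\langle\theta\rangle$. It therefore equals its average value, which is 12. Choose $D$ with $c_{Q_1}(D)=0$; then $c_{Q_2}(D)=3$. For one of the classes $D\pm\theta$, we get $c_{Q_1}=1$ and $c_{Q_2}=2$. So, $Q_3$ contributes $12-3-5=4$, whereas it can only contribute 0, 3, 5 or 6.

Let $N=8$. We first find an element of order 8 in $\tau$. Write $-K_X=2A+\theta_0$ with $\theta_0\in\tau$. Since $\chi(\mathcal O_{\hX})=1$, every involution $\iota\in G$ has a fixed point; let $Q$ be its image on $X$. The character $\iota$ factors through the image of $\tau$ in $C_Q$, so $C_Q$ has even order. The class $\theta_0$ is an odd multiple of the generator $K_X$ of $C_Q$, whence $\iota(\theta_0)=-1$. Thus $G$ has only one involution, and the Sylow 2-subgroup of $\tau$ is cyclic. So, there is $\theta\in\tau$ of order 8.

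Consider the points $Q$ of the basket with $c_Q(4\theta)\neq0$. At each of them $\theta$ has order 8. Since $\Sigma(4\theta)=2$, their indices add up to 16. For every class $D$, we have
\[
2\bigl(\Sigma(D)-\Sigma(D+4\theta)\bigr)=\sum_Q\left(c_Q(D)-\frac r4\right)=\sum_Qc_Q(D)-4.
\]
Hence $\sum_Qc_Q(D)=4$ if $D=\theta$ or $\deg D=1$. Taking $D=\theta$, we see that there are two points $Q_1,Q_2$ of index 8, with $c_{Q_1}(\theta)=1$ and $c_{Q_2}(\theta)=3$. Choose $D$ of degree 1 with $c_{Q_1}(D)=0$. Then $c_{Q_2}(D)=4$, so $c_{Q_1}(D+\theta)=c_{Q_2}(D+\theta)=1$. This is a contradiction.

\subsection{Case $\boldsymbol{s_1=1}$}

Let $T$ be the unique effective divisor of degree 1 on $X$.

\begin{lemma}\label{lem: contract}
There is a link \eqref{eq: link} with $E'=T$.
\end{lemma}
\begin{proof}
Let $P\in X$ be the image of the points of index 3. By Lemma~\ref{lem: small}(2), an effective divisor of degree 3 which does not contain $T$ avoids $P$. So, a class of degree 3 contributes at most 1 to $h_3-h_2=2N-5\geqslant3$, and contributes only if it is Cartier at $P$. Thus there are three pairwise non-equivalent effective divisors of degree 3 not containing $T$. Their differences lie in $\ker(\tau\to C_P)$, a group of order~$N$.

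Let $\ell\in\{2,5\}$ be the prime divisor of $N$. Since $T\cdot A^2=(N-3)/(3|\tau|)$, the divisor $T$ contains a point $Q$ whose index $r$ is divisible by the $\ell$-part of $|\tau|$. The points of $\hX$ have index 1 or 3, so the $\ell$-primary part of $\tau$ injects into $C_Q$. Hence our three divisors have distinct classes in $C_Q$. One of them, say $T'$, is equivalent to neither $0$ nor $-K_X$ near $Q$.

For $F$ over $Q$ as in (T2), we get $\ord_F(T)\geqslant1/r$ and $\ord_F(T')\geqslant2/r$. Both divisors thus have positive excess at $F$. The pencil spanned by their suitable multiples is mobile and yields a link with $\eps_E(T)>0$. By \eqref{eq: degree}, we have $\deg\chi_*T<1$, so $T$ is contracted.
\end{proof}

To exclude such a link, we need to count divisors of small discrepancy.

\begin{lemma}\label{lem: count}
Let $Q$ be a terminal threefold point of index $r\geqslant5$ whose basket has $k$ points, and let $a<1$. Then there are at most $k$ divisors over $Q$ with discrepancy $a$.
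\end{lemma}
\begin{proof}
We use the coordinates of (T3). Let $F$ be such a divisor and $v=\ord_F$. The invariant form $\frac{dx}{x}\wedge\frac{dz}{z}\wedge\frac{dw}{w}$ has order $a-v(z)-v(w)$ along $F$. This is an integer, and it is at most $-1$ because $v(z)>0$ and $v(w)\geqslant1$.

The functions $xz^{-b}$, $z^r$ and $w$ define a bimeromorphic map from our model to the product of $\PP^1$ and a polydisc. Up to a constant, our form becomes the standard logarithmic form in these coordinates. The latter has at most simple poles, and only along monomial valuations. Hence $v$ is monomial, $v(z)=a$ and $v(w)=1$. So, $v$ is determined by $v(x)\in ab+\ZZ$. As $\varphi$ contains the monomial $w^k$, we have $0<v(x)<v(\varphi)\leqslant k$. This leaves at most $k$ possibilities.
\end{proof}

\begin{proposition}\label{prop: last}
There is no link \eqref{eq: link} with $E'=T$.
\end{proposition}
\begin{proof}
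Suppose there is one; then $e=1$. Comparing degrees on both ends of the link, we get $-K_Y\sim_\QQ2(E+E')$. In particular, $-K_Y$ is big. Let $Y'$ be the first threefold in the sequence $Y\dashrightarrow\overline Y$ whose anticanonical divisor is nef. It exists because $f$ and $g$ are $K$-negative, and all steps from $Y$ to $Y'$ are inverses of flips.

Any lift to $\Cl(Y)$ of an element of $\tau$ is $\QQ$-linearly equivalent to a multiple of $E$. This multiple is integral, since $E$ has degree 1 on $X'$. Hence the torsion subgroup of $\Cl(Y)=\Cl(Y')$ maps isomorphically onto $\tau$. So, $\pi$ extends to $G$-covers, \'etale in codimension 1, of all threefolds from $Y$ to $Y'$. Let $W$ be the cover of $Y'$ and $L'$ be the pull-back of $E+E'$. Then $W$ is terminal, and $-K_W\sim2L'$ is nef and big. We mark the invariants of $(W,L')$ with a prime.

The birational contraction $W\dashrightarrow\hX$ maps $L'$ to the class $L$. Therefore, $s_1'=1$ and $s_2'\leqslant s_2$, \textit{i.e.}~$\sigma'\leqslant N$. Also $d'<d$, because the volume of $-K_Y=-f^*K_X-a(E)E$ is strictly smaller than that of the ample divisor $-K_X$.

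We claim that the basket of $W$ has at least $N$ points. Choose $G$-conjugate divisors $F_1,\ldots,F_N$ of discrepancy $1/3$, one over each point of index 3 of $\hX$. None of them lies over $E$. Indeed, $\ord_E(T)=1+a(E)/2$ by \eqref{eq: degree}, so we would get $\ord_{F_i}(\pi^*T)=7/6\notin\frac13\ZZ$. Thus the $F_i$ are exceptional over $W$ and have the same discrepancy $a$ there.

The extraction of $E$ and the inverses of flips do not increase discrepancies. They strictly decrease those of the divisors centred on the modified locus; see \cite[Lemma~3.38]{KM}. So, $a\leqslant1/3$. If $a=1/3$, then the $N$ points of index 3 survive on $W$. If $a<1/3$, then the $F_i$ are centred at points of index at least 5, as all indices on $W$ are odd. In this case the claim follows from Lemma~\ref{lem: count}.

Since $\sigma'\leqslant N$, the basket of $W$ consists of exactly $N$ pairs $(1,r_i)$, where $r_i\geqslant3$. By \eqref{eq: sk},
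\[
d'=N-2-\sum_{i=1}^N\frac1{r_i}\geqslant\frac23N-2=d,
\]
which is a contradiction.
\end{proof}

Lemma~\ref{lem: contract} and Proposition~\ref{prop: last} contradict each other. This completes the proof of the main theorem.

\section{Higher dimensions}\label{sec: high}

Our argument depends on (T2): a terminal threefold point of large index has a divisor of small discrepancy over it. This is no longer so in high dimension, and the theorem itself fails there. The multiplicity estimate below is in the style of J.~Johnson and J.~Koll\'ar \cite{JK}.

\begin{proposition}
For every $q\geqslant1$, there is a birationally superrigid $\QQ$-Fano variety $X$ with $\Cl(X)\simeq\ZZ$ and Fano index $q$.
\end{proposition}
\begin{proof}
Let $p_1<\dots<p_m$ be the first $m$ primes and $\Pi$ be their product. Take $m$ so large that $\Pi\geqslant6mq\,p_m^2$. Set $a_i=\Pi/p_i$, and choose $2p_i\leqslant n_i<3p_i$ with $n_ia_i\equiv q\pmod{p_i}$. Then $\sum n_ia_i-q=l\Pi$ with $1\leqslant l<3m$. Consider the weighted hypersurface
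\[
X=\Bigl\{\sum_{i=1}^m\sum_{j=1}^{n_i}x_{ij}^{\,lp_i}=0\Bigr\},\qquad\deg x_{ij}=a_i.
\]
Its punctured affine cone $U$ is smooth. Suppose that $\zeta\in\CC^*\setminus\{1\}$ fixes a point of $U$. Then $\zeta^\Pi=1$, and $\zeta^{a_i}$ is a non-trivial root of unity of order $p_i$ for some $i$. This root is an eigenvalue of multiplicity $n_i$ on the tangent space, so the age of $\zeta$ is at least $n_i/p_i\geqslant2$. By the toric formula for discrepancies of cyclic quotients \cite[Section~4]{Reid}, we have $a(F)\geqslant1$ for every exceptional divisor $F$ over $X$.

The cone is factorial by Grothendieck's theorem on isolated hypersurface singularities of dimension at least 4, and $\CC^*$ acts freely in codimension 1. Hence $\Cl(X)$ is generated by $\mathcal O_X(1)$. By adjunction, $-K_X\sim\mathcal O_X(q)$.

An effective divisor $D$ of degree $k$ is cut out by a polynomial of ordinary degree at most $kp_m/\Pi$. By B\'ezout's theorem, its multiplicity at any point of $U$ is at most $lp_m\cdot kp_m/\Pi\leqslant k/(2q)$. So, the pair $(X,\frac{2q}{k}D)$ is log canonical. Therefore,
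\[
\frac qk\ord_F(D)\leqslant\frac{a(F)+1}{2}\leqslant a(F)
\]
for all exceptional $F$. In particular, $(X,\frac qk\mathcal M)$ is canonical for every mobile system $\mathcal M$ of degree $k$. By the Noether--Fano inequality \cite[Theorem~4.2]{Corti}, the variety $X$ is birationally superrigid.
\end{proof}

\end{document}
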